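\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\LL}{\mathsf{L}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\eqL}[1]{\equiv_{\LL^{#1}}}
\newcommand{\eqC}[1]{\equiv_{\CC^{#1}}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\FPC}{\mathrm{FPC}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\rel}[1]{\mathrm{#1}}
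\newcommand{\var}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Hintikka formulae and canonical forms for pebble games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Equivalence in the $k$-pebble game, with or without counting, has a complete
invariant that is computable in polynomial time, namely the table of Hintikka
formulae of a structure. Can one also compute a canonical \emph{structure} in each
equivalence class, or recover a structure from its invariant? Are all
polynomial-time properties that respect the equivalence definable in fixed-point
logic with counting? Otto answered these questions for $k=2$ in the 1990s.

We determine their status for every $k\geq 3$, already on graphs. Without counting,
polynomial-time canonisation is possible if, and only if, $\PP=\NP$. With counting,
it would collapse the polynomial hierarchy, and deciding whether an invariant is
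realised by a graph is $\NP$-complete. Fixed-point logic with counting defines all
invariant polynomial-time properties if, and only if, all disjoint $\NP$-pairs are
$\PP$-separable.

The proofs rest on a zero-knowledge encoding of $\NP$ into graphs: a
three-variable sentence forces a witness to be present, while the $k$-variable
counting theory can be computed without knowing one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%======================================================================
\section{Introduction}\label{sec:intro}
%======================================================================

A model comparison game sorts structures into equivalence classes, and Hintikka
formulae give names to these classes. Reggio and Riba~\cite{RR23} construct such
formulae for a wide family of games, those induced by finitely accessible arboreal
adjunctions that detect path embeddings. Their construction leads from structures to
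formulae. This paper is about the way back, for finite structures and in polynomial
time.

A familiar example shows what is at stake. In the two-variable logic with counting,
all that can be said about a regular graph is that it has $n$ vertices, each of
degree $d$. It is easy to tell which pairs $(n,d)$ occur, and to write down a
standard graph for each of them, say a circulant. So we can travel in both
directions:
\[
  \text{graph}
  \quad\longmapsto\quad
  \text{Hintikka formula}
  \quad\longmapsto\quad
  \text{canonical graph}.
\]
With three variables, the theory of a strongly regular graph is again given by a few
parameters. This time nobody knows how to tell efficiently which parameters occur,
or how to produce a graph from them.

The general setting is that of the $k$-pebble adjunction, one of the main examples in
the theory of game comonads and arboreal categories~\cite{ADW17,AS21,AR23}.
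Transferring bisimilarity along this adjunction yields equivalence in the
$k$-variable logic $\LL^k$. Transferring isomorphism yields equivalence in its
counting extension $\CC^k$, which is the relation tested by the $(k-1)$-dimensional
Weisfeiler--Leman algorithm. Both relations have complete invariants computable in
polynomial time, and this raises three questions.
\begin{description}
\item[Canonisation] Given a structure, can we compute in polynomial time a canonical
  member of its class?
\item[Inversion] Given only the invariant, can we compute a member of the class?
\item[Capturing] Is every polynomial-time property that respects the equivalence
  definable in fixed-point logic with counting ($\FPC$), or at least in some logic
  that stays within these properties?
\end{description}

These questions grew out of the work of Dawar, Lindell and
Weinstein~\cite{Daw93,DLW95}, and were studied systematically by
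Otto~\cite[Ch.~6]{Ott97book}; see also Grohe's survey~\cite{Gro98}. Otto obtained
positive answers for two variables~\cite{Ott97two} and for modal
bisimilarity~\cite{Ott99}. For $k\geq3$, Grohe~\cite{Gro02} proved that the size of
the smallest structure with a given $\LL^k$-invariant has no recursive bound, so
these invariants cannot be inverted. That result does not address canonisation,
where a member of the class is supplied. Nor does it address $\CC^k$, whose
invariants determine the size of the structure. To our knowledge, the remaining
questions have been open for every $k\geq 3$.

If $\PP=\NP$ then all of them have positive answers, so negative answers must be
conditional. Our main results (Theorems~\ref{thm:canon}--\ref{thm:capture}) identify
the exact conditions. For every $k\geq3$, on the class of graphs:
\begin{enumerate}[(i)]
\item $\LL^k$-equivalence has polynomial-time canonisation if, and only if,
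  $\PP=\NP$.
\item $\CC^k$-equivalence has polynomial-time canonisation if, and only if, any
  witness for an $\NP$ statement can be turned into a canonical one in polynomial
  time. This would collapse the polynomial hierarchy.
\item The set of $\CC^k$-invariants of graphs is $\NP$-complete.
\item $\FPC$ defines all polynomial-time properties that respect
  $\CC^k$-equivalence if, and only if, all disjoint $\NP$-pairs are
  $\PP$-separable.
\end{enumerate}
In particular, if $\PP\neq\NP\cap\mathrm{coNP}$, there is a polynomial-time property
of graphs that is determined by their three-variable Hintikka formulae, but cannot be
computed from the $\CC^k$-invariant in polynomial time for any $k$.

\subsubsection*{Technical overview of our main result}
All four statements follow from one construction (Theorem~\ref{thm:hiding}). Given an
instance of an $\NP$ problem together with a witness, we build a graph $H$ such that
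\begin{itemize}
\item a witness can be extracted from \emph{any} graph that is $\LL^3$-equivalent to
  $H$, and
\item the $\CC^k$-theory of $H$ can be computed from the instance alone.
\end{itemize}
This is modelled on the zero-knowledge proofs of Goldwasser, Micali and
Rackoff~\cite{GMR89}, with $\CC^k$ in the role of the verifier.

The basic device is due to Cai, F\"urer and Immerman~\cite{CFI92}, and we use it in the
linear-algebraic form of Atserias, Bulatov and Dawar~\cite{ABD09}. It stores a value
as a twist in a large grid, where $\CC^k$ cannot read it. The difficulty is to force
the stored values to satisfy \emph{non-linear} constraints. We use the device twice,
one copy on top of the other.

The first layer stores vectors $\tau_j$. On its elements we define a system of linear
equations, whose solutions provide linear forms $\lambda_i$ together with the
numbers $\lambda_i(\tau_j)$. Solvability of this system therefore expresses that
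certain matrices have small rank. (Linear equations over the elements of such
structures are also used to express non-linear conditions in~\cite{BG17,LP25}.)

The second layer stores a solution of the linear system, with one grid for each
unknown. The grids are tied together by parity checks arranged as in Mermin's
square~\cite{Mer90}. A fixed first-order sentence then guarantees that the stored
values form a solution. On the other hand, all the twists can be moved at once by an
isomorphism, away from any pebbles, so $\CC^k$ learns nothing about them.

For (i) we use in addition that $\LL^k$ cannot see the dimension of a large vector
space. We produce an equivalence class with a large member that is easy to write
down, and whose small members all contain a witness. If there is a small member,
then the canonical one is small as well.

\subsubsection*{Organization of the paper}
We collect background material in \S\ref{sec:prelim} and state our results in
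\S\ref{sec:results}. The two layers are built in \S\ref{sec:first} and
\S\ref{sec:second}. In \S\ref{sec:graphs} we pass to graphs and to three variables,
and in \S\ref{sec:proof} we assemble the proofs.

%======================================================================
\section{Preliminaries}\label{sec:prelim}
%======================================================================

Structures are finite, non-empty and relational. Graphs are simple and undirected,
and algorithms receive them as adjacency matrices. We write $|H|$ for the number of
vertices of $H$, and $\delta_{u,v}\in\F$ for the Kronecker symbol.

\subsection{Finite-variable logics}
The logic $\LL^k$ consists of the first-order formulae in the variables
$x_1,\dots,x_k$. The logic $\CC^k$ also allows the quantifiers $\exists^{\geq m}x_i$.
Formulae are represented with shared subformulae, that is, as circuits. We write
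$\eqL{k}$ and $\eqC{k}$ for agreement on all sentences of these logics. For fixed
$k$, both relations are decidable in polynomial time, and $\eqL{k}$ is characterised
by the $k$-pebble game; see~\cite{Ott97book}.

Suppose that finitely many sets of tuples are defined by $\CC^k$-formulae, possibly
with parameters. Then ``their sizes add up to at least $m$'' is expressible in
$\CC^k$, by counting one coordinate at a time and truncating all counts at $m$.

\subsection{Hintikka formulae and invariants}
Let $H$ be a graph with $n$ vertices. Colour each $k$-tuple $\vec a$ of vertices by
its atomic type, and refine as follows. The new colour of $\vec a$ consists of its
old colour together with, for each $i\leq k$ and each old colour $c$, the number of
vertices $v$ such that $\vec a[v/i]$ has colour $c$. Number the new colours in
lexicographic order, and repeat until the partition is stable. Each colour of each
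round is defined by a $\CC^k$-formula, its Hintikka formula.

The \emph{invariant} $I_k(H)$ consists of $n$ in unary, the atomic type of each
stable colour, and the table of the above numbers for the stable colours. Up to
polynomial-time recoding, this is the invariant of~\cite{Ott96,Ott97book}. It is
computable in polynomial time, and $I_k(H)=I_k(H')$ if, and only if, $H\eqC{k}H'$.

\begin{lemma}\label{lem:inv}
Fix $k$.
\begin{enumerate}[(1)]
\item\label{it:eval} The truth value of a $\CC^k$-sentence $\varphi$ in $H$ can be
  computed from $\varphi$ and $I_k(H)$ in polynomial time.
\item\label{it:oracle} $I_k(H)$ can be computed in time polynomial in $n$ by an
  algorithm that is given only $n$ and an oracle for the truth of $\CC^k$-sentences
  in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:eval} For each subformula, compute the set of stable colours that satisfy it.
The table handles the quantifiers.

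\ref{it:oracle} Suppose we have the formulae for the colours of some round. A colour
of the next round is a list of polynomially many bounded numbers. Each prefix of such
a list is defined by a conjunction of an old formula and formulae
$\exists^{=m}x_i\,\chi$ with $\chi$ old. The oracle tells us whether some tuple
realises the prefix. At most $n^k$ prefixes of each length are realised, so we find
them all by extending one entry at a time. There are at most $n^k$ rounds, and with
sharing all queries have polynomial size.
\end{proof}

All we need to know about $\FPC$ is the following.

\begin{fact}[Otto \cite{Ott96,Ott97book}]\label{fact:otto}
A class $Q$ of graphs is definable in $\FPC$ if, and only if, there are $k$ and a set
of strings $W\in\PP$ such that $Q=\{H\mid I_k(H)\in W\}$.
\end{fact}

\subsection{Notions from complexity theory}
An \emph{$\NP$-relation} is a polynomial-time decidable relation $\rho(x,w)$ in which
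$|w|$ is bounded by a polynomial in $|x|$.

\begin{definition}
We say that \emph{$\NP$ has canonical witnesses} if for every $\NP$-relation $\rho$
there is a polynomial-time function $f$ such that, whenever $\rho(x,w)$ and
$\rho(x,w')$ hold, we have $f(x,w)=f(x,w')$ and $\rho(x,f(x,w))$.
\end{definition}

Conditions of this kind were studied by Blass and Gurevich~\cite{BG84} and by Fortnow
and Grochow~\cite{FG11}. This one implies $\NP=\mathrm{UP}$, since we may accept
only the witnesses fixed by $f$. It also gives a nondeterministic polynomial-time
machine that outputs one and the same satisfying assignment on all its accepting
runs on a satisfiable formula. By the theorem of Hemaspaandra, Naik, Ogihara and
Selman~\cite{HNOS96}, the polynomial hierarchy then collapses to
$\mathrm{ZPP}^{\NP}$.

A \emph{disjoint $\NP$-pair} is a pair $(U_0,U_1)$ of disjoint sets in $\NP$. It is
\emph{$\PP$-separable} if some set in $\PP$ contains $U_1$ and is disjoint from
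$U_0$. There are inseparable pairs if $\PP\neq\NP\cap\mathrm{coNP}$, and also if
$\PP\neq\mathrm{UP}$~\cite{GS88}. A pair $(A_0,A_1)$ is \emph{complete} if for every
pair $(U_0,U_1)$ some polynomial-time function maps $U_0$ into $A_0$ and $U_1$ into
$A_1$. Whether a complete pair exists is an open problem of Razborov~\cite{Raz94}.

\subsection{Toroidal grids}\label{sec:grid}
For $g\geq3$, let $G$ be the $g\times g$ toroidal grid, with edge set $E$. We fix a
\emph{base vertex} $u_0$ and, at each vertex, an ordering $e_1,\dots,e_4$ of the four
incident edges. For $\beta\colon E\to\F$ we put
$\partial\beta(u)=\sum_{e\ni u}\beta_e$. A path $P$ from $v$ to $v'$ is identified
with the indicator function of its edge set, so that
$\partial P(u)=\delta_{u,v}+\delta_{u,v'}$.

Let $F\subseteq E$ with $|F|<g$. Some row cycle and some column cycle of $G$ avoid
$F$. Since every row meets every column, all such cycles lie in one component of
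$G-F$, which we call $h(F)$. This is the usual haven in a grid, cf.~\cite{ST93}.

\begin{lemma}\label{lem:haven}
Let $F\subseteq F'\subseteq E$ with $|F'|<g$.
\begin{enumerate}[(1)]
\item $h(F')\subseteq h(F)$. In particular, any vertex of $h(F)$ is joined to any
  vertex of $h(F')$ by a path that avoids $F$.
\item Every vertex of $h(F)$ is incident with an edge outside $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $h(F')$ is connected in $G-F$ and contains a row that avoids $F$. This
gives~(1). For~(2), note that $h(F)$ is connected in $G-F$ and has more than one
vertex.
\end{proof}

%======================================================================
\section{Canonisation, inversion and capturing}\label{sec:results}
%======================================================================

\subsection{Main results}
A \emph{canonisation} of an equivalence relation $\approx$ on graphs is a function
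$c$ from adjacency matrices to adjacency matrices such that $c(H)\approx H$, and such
that $H\approx H'$ implies $c(H)=c(H')$.

\begin{theorem}[Canonisation]\label{thm:canon}
Let $k\geq3$.
\begin{enumerate}[(1)]
\item\label{it:canonL} The relation $\eqL{k}$ has a polynomial-time canonisation if,
  and only if, $\PP=\NP$.
\item\label{it:canonC} The relation $\eqC{k}$ has a polynomial-time canonisation if,
  and only if, $\NP$ has canonical witnesses. In that case $\NP=\mathrm{UP}$ and the
  polynomial hierarchy collapses to $\mathrm{ZPP}^{\NP}$.
\end{enumerate}
\end{theorem}

An \emph{inversion} of $I_k$ is an algorithm that, given $I_k(H)$, returns a graph
with the same invariant.

\begin{theorem}[Inversion]\label{thm:inversion}
Let $k\geq3$. The set $\{I_k(H)\mid H\text{ a graph}\}$ is $\NP$-complete. Hence
$I_k$ has a polynomial-time inversion if, and only if, $\PP=\NP$.
\end{theorem}

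\begin{theorem}[Capturing]\label{thm:capture}
The following statements are equivalent:
\begin{enumerate}[(i)]
\item\label{it:capC} Every polynomial-time class of graphs that is closed under
  $\eqC{k}$, for some $k$, is definable in $\FPC$.
\item\label{it:capL} Every polynomial-time class of graphs that is closed under
  $\eqL{3}$ is definable in $\FPC$.
\item\label{it:capsep} Every disjoint $\NP$-pair is $\PP$-separable.
\end{enumerate}
\end{theorem}

One may hope that a logic other than $\FPC$ does better. Say that
$\approx$-invariant polynomial time has an \emph{effective syntax} if there is a
computable list of polynomial-time machines that decide exactly the polynomial-time
classes of graphs closed under $\approx$.

\begin{corollary}\label{cor:syntax}
Let $k\geq3$. If $\eqL{k}$-invariant or $\eqC{k}$-invariant polynomial time has an
effective syntax, then there is a complete disjoint $\NP$-pair.
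\end{corollary}

\subsection{Rank systems}
We encode $\NP$ problems in the following form.

\begin{definition}
A \emph{rank system} $S$ consists of
\begin{itemize}
\item a finite set of \emph{unknowns}, ranging over $\F$;
\item a set of equations $p+p'+p''=b$, where $p,p',p''$ are unknowns (not
  necessarily distinct) and $b\in\F$;
\item a list of matrices, called \emph{blocks}, whose entries are unknowns. Exactly
  one block is declared \emph{free}, and the others are \emph{tight}.
\end{itemize}
A \emph{solution} of $S$ is an assignment $\alpha$ that satisfies the equations and
gives each tight block rank at most~$1$. The \emph{rank} of $\alpha$ is the rank that
it gives to the free block.
\end{definition}

We regard $S$ as a linearly ordered structure in a fixed signature. Its elements are
the unknowns, the blocks, and the rows and columns of the blocks. If row $i$ and
column $j$ belong to the same block, $p_{ij}$ denotes the corresponding entry.

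\begin{example}\label{ex:circuit}
Let $C$ be a Boolean circuit with gates $\neg$ and $\wedge$. Take one unknown for each
wire, and two unknowns $\mathbf0,\mathbf1$ that are fixed to these values by
equations. Add the equation $p+q+\mathbf 0=1$ for each gate $q=\neg p$, and an
equation that fixes the output wire to $1$. For each gate $q=p\wedge p'$ add the tight
block
\[
  \begin{pmatrix}\mathbf1&p\\ p'&q\end{pmatrix},
\]
which has rank at most $1$ exactly when $q=pp'$. Let the free block be $(\mathbf0)$.
The solutions of the resulting system $S_C$ are the accepting evaluations of $C$.
\end{example}

\subsection{The hiding theorem}
The results above are consequences of the following statement.

\begin{theorem}\label{thm:hiding}
There are an $\LL^3$-sentence $\theta$ about graphs, $\LL^3$-sentences $\theta_S$ that
imply $\theta$ and are computable from $S$ in polynomial time, and a polynomial-time
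algorithm $\Dec$, with the following property.
\begin{enumerate}[(a)]
\item\label{it:sound} If $H\models\theta$, then $H\models\theta_S$ for exactly one rank
  system $S$, and $\Dec(H)=(S,\alpha)$, where $\alpha$ is a solution of $S$ of rank at
  most $\log_2|H|$.
\end{enumerate}
Moreover, for each $k\geq3$ there are algorithms $\Enc_k$, $\Sim_k$ and a constant
$d_k$ such that the following hold whenever $d\geq1$ and $\alpha$ is a solution of $S$
of rank at most $d$.
\begin{enumerate}[(a),resume]
\item\label{it:complete} $\Enc_k(S,\alpha,d)$ is a graph satisfying $\theta_S$. It is
  computed in time polynomial in $|S|$ and $2^d$, and its number of vertices can be
  computed within the same bound from $S$ and $d$ alone.
\item\label{it:sim} For each $\CC^k$-sentence $\varphi$, $\Sim_k(S,d,\varphi)$ is the
  truth value of $\varphi$ in $\Enc_k(S,\alpha,d)$. It is computed in time polynomial
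  in $|S|$, $2^d$ and $|\varphi|$. In particular, the $\eqC{k}$-class of
  $\Enc_k(S,\alpha,d)$ does not depend on $\alpha$.
\item\label{it:dim} For $d\geq d_k$, the $\eqL{k}$-class of $\Enc_k(S,\alpha,d)$
  depends on neither $\alpha$ nor $d$.
\end{enumerate}
\end{theorem}

Note that $\theta$ and $\Dec$ do not depend on $k$. This will matter in the proof of
Theorem~\ref{thm:capture}.

%======================================================================
\section{Hiding vectors}\label{sec:first}
%======================================================================

Throughout this section and the next, $G$ is a toroidal grid of side $g$ as
in~\S\ref{sec:grid}. The signatures and axioms do not depend on $g$.

\subsection{The structures \texorpdfstring{$X(S,d,\tau)$}{X}}
Let $S$ be a rank system and let $d\geq1$. Put $V_B=\F$ for each tight block $B$, and
$V_B=\F^d$ for the free block. Let $\tau$ assign a vector $\tau_j\in V_B$ to each
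column $j$ of each block $B$.

\begin{definition}
The structure $X(S,d,\tau)$ has the following elements, with a unary predicate for
each sort:
\begin{itemize}
\item the elements of $S$, and the vertices and edges of $G$;
\item a \emph{vector} $(B,t)$ for each block $B$ and each $t\in V_B$;
\item a \emph{share} $(j,e,t)$ for each column $j$ of a block $B$, each $e\in E$ and
  each $t\in V_B$. We say that this share lies \emph{over} $(j,e)$.
\end{itemize}
It has the relations of $S$, a predicate for $u_0$, and a relation that lists the four
edges at each vertex in order. It has relations that assign each vector to its block
and each share to its pair $(j,e)$, and the graph of addition in each $V_B$. Finally,
it has two relations $\rel{Act}$ and $\rel{Sum}$:
\begin{itemize}
\item $\rel{Act}$ consists of the triples $\big((j,e,t),(B,t'),(j,e,t+t')\big)$, where
  $j$ is a column of $B$;
\item $\rel{Sum}$ consists of the tuples
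  $\big(u,(j,e_1,t_1),\dots,(j,e_4,t_4)\big)$ such that $e_1,\dots,e_4$ is the list of
  edges at $u$ and
  \begin{equation}\label{eq:sum}
    t_1+t_2+t_3+t_4=\delta_{u,u_0}\,\tau_j.
  \end{equation}
\end{itemize}
We write $X(S,d,\tau)^+$ for the expansion in which each vertex and each edge of $G$
has a unary predicate of its own.
\end{definition}

Let $\Theta_1$ be a first-order sentence that says the following.
\begin{enumerate}[({A}1)]
\item\label{ax:system} The unknowns, blocks, rows and columns form a linearly ordered
  structure that describes a rank system.
\item\label{ax:graph} Each vertex has exactly one list, which consists of four distinct
  edges. Each edge occurs in the lists of exactly two vertices. There is exactly one
  base vertex $u_0$.
\item\label{ax:space} The vectors of each block $B$ form an $\F$-vector space $V_B$,
  which has at most two elements if $B$ is tight.
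\item\label{ax:share} There is a share over $(j,e)$ for each column $j$ and each edge
  $e$.
\item\label{ax:correct} Let $j$ be a column of $B$, let $u$ be a vertex with list
  $e_1,\dots,e_4$, and let $x_l$ be a share over $(j,e_l)$ for $l=1,\dots,4$. Then there
  are $w\in V_B$ and a share $x_1'$ over $(j,e_1)$ such that $\rel{Act}(x_1,w,x_1')$ and
  $\rel{Sum}(u,x_1',x_2,x_3,x_4)$.
\end{enumerate}
Each $X(S,d,\tau)$ is a model of $\Theta_1$. For~\ref{ax:correct}, take the vector $w$
by which~\eqref{eq:sum} fails.

\subsection{A linear system for ranks}
To a model $X$ of $\Theta_1$ we attach a system $\Lambda(X)$ of linear equations over
$\F$. It has a variable $\var{x}{x'}$ for each pair of elements of $X$. For an unknown
$p$, we abbreviate $\var pp$ to $\langle p\rangle$. In the list below, $i$ ranges over
the rows and $j$ over the columns of an arbitrary block $B$.
\begin{enumerate}[({E}1)]
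\item\label{eq:lin} $\langle p\rangle+\langle p'\rangle+\langle p''\rangle=b$, for each
  equation $p+p'+p''=b$ of the rank system.
\item\label{eq:add} $\var iw+\var i{w'}+\var i{w+w'}=0$, for all $w,w'\in V_B$.
\item\label{eq:act} $\var ix+\var iw+\var i{x'}=0$, whenever $w\in V_B$, the shares
  $x,x'$ lie over the same pair $(j,e)$, and $\rel{Act}(x,w,x')$.
\item\label{eq:vertex} Whenever $u$ has list $e_1,\dots,e_4$, the share $x_l$ lies over
  $(j,e_l)$, and $\rel{Sum}(u,x_1,\dots,x_4)$:
  \[
    \sum_{l=1}^4\var i{x_l}=0\ \text{ if }u\neq u_0,
    \qquad
    \sum_{l=1}^4\var i{x_l}+\langle p_{ij}\rangle=0\ \text{ if }u=u_0.
  \]
\end{enumerate}
We identify an equation $\xi_1+\dots+\xi_m=b$ with the tuple $(b;\xi_1,\dots,\xi_m)$.
Here $m\leq5$, and for each $m$ and $b$ a fixed first-order formula defines the tuples
that belong to $\Lambda(X)$.

\begin{lemma}\label{lem:rank}
\leavevmode
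\begin{enumerate}[(1)]
\item\label{it:rank-sound} Let $X\models\Theta_1$ describe the rank system $S$, and let
  $s$ be a solution of $\Lambda(X)$. Then $p\mapsto s\langle p\rangle$ is a solution
  of $S$ of rank at most $\log_2|X|$.
\item\label{it:rank-complete} From a solution $\alpha$ of $S$ of rank at most $d$ one
  can compute $\tau$ and a solution of $\Lambda(X(S,d,\tau))$, in time polynomial in
  $|S|$, $2^d$ and $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:rank-sound} The equations of $S$ hold by~\ref{eq:lin}. Fix a block $B$.
By~\ref{eq:add}, each row $i$ of $B$ gives a linear form
$\lambda_i(w)=s\var iw$ on $V_B$. Fix a column $j$ of $B$, and choose a share $x_e$
over $(j,e)$ for each edge $e$. For each vertex $u$, apply~\ref{ax:correct} to the four
chosen shares at $u$, and call the resulting vector $w_u$. Adding the corresponding
instances of~\ref{eq:act} and~\ref{eq:vertex}, we get for every row $i$
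\[
  \sum_{e\ni u}s\var i{x_e}+\lambda_i(w_u)=\delta_{u,u_0}\,s\langle p_{ij}\rangle .
\]
Sum this over all $u$. By~\ref{ax:graph} each edge contributes twice, so
\[
  s\langle p_{ij}\rangle=\lambda_i(\tau_j),
  \qquad\text{where }\tau_j=\textstyle\sum_u w_u .
\]
The vector $\tau_j$ does not depend on $i$. Hence the block has rank at most
$\dim V_B$. This is at most $1$ if $B$ is tight, and at most $\log_2|X|$ in any case.

\ref{it:rank-complete} By Gaussian elimination, find for each block $B$ linear forms
$\lambda_i$ on $V_B$ and vectors $\tau_j\in V_B$ with
$\alpha(p_{ij})=\lambda_i(\tau_j)$. For rows $i$ and columns $j$ of $B$, put
\[
  s\langle p\rangle=\alpha(p),\qquad
  s\var i{(B,t)}=s\var i{(j,e,t)}=\lambda_i(t),
\]
and give all other variables the value $0$. Then \ref{eq:lin}--\ref{eq:act} hold, and
\ref{eq:vertex} follows by applying $\lambda_i$ to~\eqref{eq:sum}.
\end{proof}

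\subsection{What the first layer hides}
The first part of the next lemma is the argument of~\cite{CFI92,ABD09}. We give it in
a form that we shall adapt in~\S\ref{sec:graphs}.

\begin{lemma}\label{lem:first}
Let $K<g$.
\begin{enumerate}[(1)]
\item\label{it:twist} $X(S,d,\tau)^+\eqC{K}X(S,d,0)^+$ for all $\tau$.
\item\label{it:dimension} $X(S,d,0)^+\eqL{K}X(S,d',0)^+$ for all $d,d'\geq K$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:twist} Write $Y=X(S,d,0)^+$. For a vertex $v$, let $X_v$ be defined like
$X(S,d,\tau)^+$, but with $\delta_{u,v}$ in place of $\delta_{u,u_0}$
in~\eqref{eq:sum}. All these structures have the same universe. If $P$ is a path from
$v$ to $v'$, then
\[
  (j,e,t)\longmapsto(j,e,t+P_e\tau_j),
\]
extended by the identity on the other elements, is an isomorphism $X_v\to X_{v'}$.

For a $K$-tuple $\vec a$, let $F(\vec a)$ be the set of edges over which its shares
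lie. We show by induction on $\varphi\in\CC^K$ that
\[
  X_v\models\varphi(\vec a)\iff Y\models\varphi(\vec a)
  \qquad\text{whenever }v\in h(F(\vec a)).
\]
The structures $X_v$ and $Y$ differ only on tuples that involve shares over all four
edges at $v$. So the atomic case follows from Lemma~\ref{lem:haven}. The connectives
are immediate.

Let $\varphi=\exists^{\geq m}x_i\,\psi$, and let $F_0$ be the set of edges used by the
entries of $\vec a$ other than $a_i$. Then $v\in h(F_0)$. Partition the universe into
the set of non-shares and, for each edge $e$, the set of shares over $e$. On the first
part, the two structures have the same witnesses for $\psi$ by induction. For the part
over $e$, pick $v'\in h(F_0\cup\{e\})$ and a path from $v$ to $v'$ that avoids $F_0$.
The isomorphism $X_v\to X_{v'}$ fixes the entries other than $a_i$, and permutes the
part. So the part contains as many witnesses in $X_v$ as in $X_{v'}$. By induction, it
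contains as many in $X_{v'}$ as in $Y$.

This proves the claim. Taking $v=u_0$ and a tuple without shares gives~\ref{it:twist}.

\ref{it:dimension} In the $K$-pebble game, Duplicator copies everything except the
coordinates $t$ of the vectors and shares of the free block. She maintains a linear
isomorphism between the spans of these coordinates on the two sides. After a pebble is
lifted, the spans have dimension less than $K$. So the isomorphism can be extended to
any further vector on either side. Since $\tau=0$, atomic formulae impose only
homogeneous linear equations on the coordinates, and so they are preserved.
\end{proof}

%======================================================================
\section{Certifying solvability}\label{sec:second}
%======================================================================

Whether $\Lambda(X)$ is solvable depends on the hidden vectors. We now enlarge $X$ so
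that solvability follows from a first-order sentence.

A \emph{state} is a pair $\omega=(v,\beta)$ of a vertex $v$ of $G$ and a function
$\beta\colon E\to\F$ such that
\begin{equation}\label{eq:state}
  \partial\beta(u)=\delta_{u,u_0}+\delta_{u,v}\qquad\text{for all }u.
\end{equation}
The \emph{initial state} is $\omega_0=(u_0,0)$.

\begin{definition}\label{def:Z}
Let $X=X(S,d,\tau)$, let $s$ be a solution of $\Lambda(X)$, and let
$\omega=(v,\beta)$ be a state. The structure $Z(X,s,\omega)$ consists of $X$, whose
elements are marked as \emph{old}, together with a \emph{token} $(\xi,e,t)$ for each
variable $\xi\in X^2$, each $e\in E$ and each $t\in\F$. A $4$-ary relation records that
this token lies \emph{over} $(\xi,e)$. There are two further kinds of relations.
\begin{itemize}
\item $\rel{Row}$ consists of the tuples
  $\big(u,(\xi,e_1,t_1),\dots,(\xi,e_4,t_4)\big)$ such that $e_1,\dots,e_4$ is the list
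  of edges at $u$ and
  \[
    t_1+t_2+t_3+t_4=\delta_{u,v}\,s(\xi).
  \]
\item For $1\leq m\leq5$ and $b\in\F$, the relation $\rel{Col}_{m,b}$ consists of the
  tuples $\big((\xi_1,e,t_1),\dots,(\xi_m,e,t_m)\big)$ such that
  $(b;\xi_1,\dots,\xi_m)\in\Lambda(X)$ and
  \[
    t_1+\dots+t_m=b\,\beta_e.
  \]
\end{itemize}
\end{definition}

Let $\sigma$ be the signature of these structures. Let $\Theta$ be a first-order
$\sigma$-sentence that says the following.
\begin{enumerate}[({B}1)]
\item\label{ax:old} The old elements form a model $X$ of $\Theta_1$.
\item\label{ax:token} There is a token over $(\xi,e)$ for each $\xi\in X^2$ and each
  edge $e$.
\item\label{ax:square} Let $(b;\xi_1,\dots,\xi_m)\in\Lambda(X)$, let $u$ be a vertex
  with list $e_1,\dots,e_4$, and let $z_{il}$ be a token over $(\xi_i,e_l)$ for
  $i\leq m$ and $l\leq4$. Then, among the $m+4$ statements
  \[
    \rel{Row}(u,z_{i1},\dots,z_{i4})\quad(i\leq m),
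    \qquad
    \rel{Col}_{m,b}(z_{1l},\dots,z_{ml})\quad(l\leq4),
  \]
  the number of false ones is congruent to $b\,\delta_{u,u_0}$ modulo $2$.
\end{enumerate}

\begin{lemma}\label{lem:cert}
\leavevmode
\begin{enumerate}[(1)]
\item\label{it:cert-complete} Each $Z(X,s,\omega)$ is a model of $\Theta$.
\item\label{it:cert-sound} If $X$ is the old part of a model of $\Theta$, then
  $\Lambda(X)$ is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:cert-complete} Only~\ref{ax:square} needs checking. Let
$z_{il}=(\xi_i,e_l,t_{il})$. Modulo $2$, the number of false statements is
\[
  \sum_i\Big(\sum_l t_{il}+\delta_{u,v}\,s(\xi_i)\Big)
  +\sum_l\Big(\sum_i t_{il}+b\,\beta_{e_l}\Big)
  =\delta_{u,v}\,b+b\,\partial\beta(u),
\]
because $s$ solves the equation. By~\eqref{eq:state}, this is $b\,\delta_{u,u_0}$.

\ref{it:cert-sound} Choose one token $z_{\xi,e}$ over each pair $(\xi,e)$. Let
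$c(\xi,u)\in\F$ be $1$ if $\rel{Row}$ fails for $u$ and the four chosen tokens of $\xi$
at $u$, and $0$ otherwise. Put $s(\xi)=\sum_u c(\xi,u)$.

Consider an equation $(b;\xi_1,\dots,\xi_m)$ of $\Lambda(X)$. Let $\gamma_e\in\F$ be $1$
if $\rel{Col}_{m,b}(z_{\xi_1,e},\dots,z_{\xi_m,e})$ fails, and $0$ otherwise.
By~\ref{ax:square}, for each vertex $u$,
\[
  \sum_{i=1}^m c(\xi_i,u)+\sum_{e\ni u}\gamma_e=b\,\delta_{u,u_0}.
\]
Sum this over all $u$. Each $\gamma_e$ occurs twice, and we are left with
$s(\xi_1)+\dots+s(\xi_m)=b$.
\end{proof}

The solution $s$ enters Definition~\ref{def:Z} only at the vertex $v$. The next lemma
lets us move this vertex. What makes it useful is that the new state does not depend
on~$s$.

\begin{lemma}\label{lem:move}
Let $\omega=(v,\beta)$ be a state and let $P$ be a path from $v$ to $v'$. Then
$\omega'=(v',\beta+P)$ is a state, and
\[
  (\xi,e,t)\longmapsto(\xi,e,t+P_e\,s(\xi)),
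\]
extended by the identity on $X$, is an isomorphism $Z(X,s,\omega)\to Z(X,s,\omega')$.
\end{lemma}

\begin{proof}
Since $\partial P(u)=\delta_{u,v}+\delta_{u,v'}$, the pair $\omega'$
satisfies~\eqref{eq:state}. The map changes the sum in a $\rel{Row}$-tuple by
$(\delta_{u,v}+\delta_{u,v'})\,s(\xi)$. It changes the sum in a
$\rel{Col}_{m,b}$-tuple by $P_e\sum_i s(\xi_i)=b\,P_e$.
\end{proof}

%======================================================================
\section{Graphs and three variables}\label{sec:graphs}
%======================================================================

Fix a number $r\geq5$ such that $\Theta$, and the formulae that define $\Lambda(X)$,
belong to $\LL^r$. All symbols of $\sigma$ have arity at most $r$. We stress that $r$
is an absolute constant.

\subsection{From structures to graphs}
We reduce the number of variables by turning tuples into elements, a standard method;
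cf.~\cite[Ch.~6]{Ott97book}. For a $\sigma$-structure $Z$, the graph $\Gamma(Z)$ has
the following vertices:
\begin{itemize}
\item the \emph{elements} $z\in Z$ and the \emph{tuples} $\vec z\in Z^r$;
\item a \emph{link} $(\vec z,i)$, adjacent to $\vec z$ and to $z_i$, for each
  $\vec z\in Z^r$ and $i\leq r$;
\item a path $c_1,\dots,c_q$ of \emph{labels}, with two pendant leaves at $c_1$ and one
  at each of the other labels.
\end{itemize}
There is one label for elements, one for tuples, one for the links of each index $i$,
and one for each symbol $R\in\sigma$. Each element, tuple and link is adjacent to its
label. In addition, $\vec z$ is adjacent to the label of an $m$-ary symbol $R$ exactly
when $R(z_1,\dots,z_m)$ holds in $Z$.

The pendant leaves are the only vertices of degree one, and the labels are their
neighbours. So three variables suffice to define $c_1$, then each $c_j$ in turn, and
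then the property of being a non-label, non-leaf neighbour of $c_j$. This gives
$\LL^3$-formulae $\rel{El}(x)$, $\rel{Tup}(x)$ and $\rel{Lab}_R(x)$ with the evident
meanings. It also gives formulae $\pi_i(x,y)$ which say that $x$ is a tuple, $y$ is an
element, and some link of index $i$ is adjacent to both. Put
\[
  \rel{Same}_{i,j}(x,x')=\exists y\,\big(\pi_i(x,y)\wedge\pi_j(x',y)\big).
\]
Here and below we use that an $\LL^3$-formula with at most two free variables can be
applied to any variables without leaving $\LL^3$, by permuting the three names.

These formulae make sense in every graph $H$. Let $\theta_0\in\LL^3$ say the following:
\begin{itemize}
\item there is a tuple, and each $\pi_i$ is a function from tuples to elements;
\item for each $i$, each tuple $x$ and each element $y$, there is a tuple $x'$ with
  $\pi_i(x',y)$ and $\rel{Same}_{j,j}(x,x')$ for all $j\neq i$.
\end{itemize}
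If $H\models\theta_0$, then every $r$-tuple of elements is of the form
$(\pi_1x,\dots,\pi_rx)$. In this case, let $D(H)$ be the $\sigma$-structure on the
elements of $H$ in which an $m$-ary symbol $R$ is interpreted as
\[
  \{(\pi_1x,\dots,\pi_mx)\mid H\models\rel{Tup}(x)\wedge\rel{Lab}_R(x)\}.
\]
Clearly $\Gamma(Z)\models\theta_0$ and $D(\Gamma(Z))\cong Z$.

\begin{lemma}\label{lem:three}
From a $\sigma$-sentence $\psi\in\LL^r$ one can compute in polynomial time a sentence
$\psi^\sharp\in\LL^3$ such that, for all graphs $H\models\theta_0$, we have
$H\models\psi^\sharp$ if, and only if, $D(H)\models\psi$.
\end{lemma}

\begin{proof}
We translate each formula $\chi(x_1,\dots,x_r)$ to a formula $\chi'(x)$, commuting with
the connectives:
\begin{align*}
  (x_i=x_j)'&=\rel{Same}_{i,j}(x,x),\\
  R(x_{i_1},\dots,x_{i_m})'&=\exists x'\Big(\rel{Tup}(x')\wedge\rel{Lab}_R(x')\wedge
     \bigwedge_{l\leq m}\rel{Same}_{i_l,l}(x,x')\Big),\\
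  (\exists x_i\,\chi)'&=\exists x'\Big(\rel{Tup}(x')\wedge
     \bigwedge_{j\neq i}\rel{Same}_{j,j}(x,x')\wedge\chi'(x')\Big).
\end{align*}
By induction, a tuple $x$ of $H$ satisfies $\chi'$ exactly when
$D(H)\models\chi(\pi_1x,\dots,\pi_rx)$. Let
$\psi^\sharp=\exists x\,(\rel{Tup}(x)\wedge\psi'(x))$. Each subformula is needed in at
most three versions, one for each name of its free variable. So the translation takes
polynomial time.
\end{proof}

\subsection{Eliminating the solution}
We now show that $k$ variables, used on the final graph, see nothing of the second
layer.

\begin{proposition}\label{prop:translate}
Fix $k\geq3$, put $K=(2k+1)r$, and let $G$ have side $g=K+1$. For each
$\CC^k$-sentence $\varphi$ about graphs there is a $\CC^K$-sentence $\varphi^*$ such
that, for every $X=X(S,d,\tau)$ and every solution $s$ of $\Lambda(X)$,
\[
  \Gamma(Z(X,s,\omega_0))\models\varphi\iff X^+\models\varphi^*.
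\]
If $\varphi\in\LL^k$, then $\varphi^*\in\LL^K$. The truth value of $\varphi^*$ in $X^+$
can be computed from $\varphi$ and $X^+$ in polynomial time, whether or not
$\Lambda(X)$ is solvable.
\end{proposition}

\begin{proof}
The graphs $\Gamma_\omega=\Gamma(Z(X,s,\omega))$ have the same vertex set for all $s$
and $\omega$. We first describe this set in terms of $X$.

An old element of $Z(X,s,\omega)$ has \emph{kind} ``old'', and is its own
\emph{support}. A token $(\xi,e,t)$ has kind $(e,t)$ and support $\xi\in X^2$. A vertex
of $\Gamma_\omega$ is built from a list of at most $r$ elements of $Z(X,s,\omega)$; the
list is empty for labels and leaves. The \emph{shape} of the vertex records
\begin{itemize}
\item whether it is an element, a tuple, a link (and of which index), or a label or
  leaf (and which one), and
\item the kinds of the members of its list.
\end{itemize}
Its support is the concatenation of their supports. Thus the vertices correspond
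bijectively to the pairs $(\varsigma,\vec a)$, where $\varsigma$ is a shape and
$\vec a\in X^{\ell(\varsigma)}$, for a suitable $\ell(\varsigma)\leq2r$.

Let $E(\varsigma)$ be the set of at most $r$ edges that occur in the kinds of
$\varsigma$. Call two shapes \emph{similar} if they differ only in the bits $t$. Say
that a state $(v,\beta)$ is \emph{safe} for
$\vec\varsigma=(\varsigma_1,\dots,\varsigma_k)$ if $v\in h(F)$, where
$F=\bigcup_iE(\varsigma_i)$. This makes sense because $|F|\leq rk<g$. The numbers of
shapes and of states depend only on $k$.

Divide the $K$ variables into $k$ groups $\vec x_1,\dots,\vec x_k$ of size $2r$, and $r$
spare ones. For each $\varphi\in\CC^k$, each $\vec\varsigma$ and each state $\omega$ that
is safe for $\vec\varsigma$, we define a formula $\varphi^{\vec\varsigma,\omega}\in\CC^K$.
Its free variables are among the first $\ell(\varsigma_i)$ variables of the groups
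$\vec x_i$. It does not depend on $X$ or $s$, and it satisfies
\begin{equation}\label{eq:translate}
  \Gamma_\omega\models\varphi\big((\varsigma_1,\vec a_1),\dots,(\varsigma_k,\vec a_k)\big)
  \iff X^+\models\varphi^{\vec\varsigma,\omega}(\vec a_1,\dots,\vec a_k).
\end{equation}
The definition is by induction on $\varphi$, and commutes with the connectives. Write
$\omega=(v,\beta)$.

\smallskip
\emph{Atomic formulae.} For vertices of given shapes, equality and adjacency are
Boolean combinations of atomic statements about the members of their lists. We check
that, once the kinds are given, each such statement is a condition on the supports
that does not involve $s$.
\begin{itemize}
\item This is clear for equality and for the relations of $X$. It is also clear for
  the relation ``lies over'', since the edges of $G$ are named in $X^+$.
\item A statement $\rel{Col}_{m,b}(z_1,\dots,z_m)$ is the conjunction of a condition on
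  the kinds and on $\beta$, and of the condition that the supports form an equation of
  $\Lambda(X)$. The latter is expressed with the help of the $r$ spare variables.
\item A statement $\rel{Row}(u,z_1,\dots,z_4)$ is false unless $u$ is a vertex, the
  tokens $z_l$ have a common support $\xi$, and their kinds $(e_l,t_l)$ list the four
  edges at $u$. In that case all four edges belong to $F$. As $\omega$ is safe,
  Lemma~\ref{lem:haven} gives $u\neq v$. So the remaining condition is
  $t_1+\dots+t_4=0$, whatever the value of $s(\xi)$.
\end{itemize}

\emph{Quantifiers.} Let $\varphi=\exists^{\geq m}x_i\,\psi$, and put
$F_0=\bigcup_{j\neq i}E(\varsigma_j)$. Then $v\in h(F_0)$. Consider a similarity class
$\Sigma$ of shapes. Its members $\varsigma$ all have the same set $E(\varsigma)$. Choose
a vertex $v_\Sigma\in h(F_0\cup E(\varsigma))$ and, by Lemma~\ref{lem:haven}, a path
$P_\Sigma$ from $v$ to $v_\Sigma$ that avoids $F_0$. These choices are independent of $X$
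and $s$. The state $\omega_\Sigma=(v_\Sigma,\beta+P_\Sigma)$ is safe for
$\vec\varsigma[\varsigma/i]$, for every $\varsigma\in\Sigma$.

Lemma~\ref{lem:move} induces an isomorphism $\Gamma_\omega\to\Gamma_{\omega_\Sigma}$. It
fixes the vertices $(\varsigma_j,\vec a_j)$ with $j\neq i$, because $P_\Sigma$ avoids
$F_0$. It permutes the vertices with shape in $\Sigma$, because it changes only the bits
$t$. Therefore the two graphs have the same number of witnesses for $\psi$ with shape in
$\Sigma$. By induction, the total number of witnesses in $\Gamma_\omega$ is
\begin{equation}\label{eq:count}
  \sum_\Sigma\ \sum_{\varsigma\in\Sigma}\
  \Big|\big\{\vec a_i\in X^{\ell(\varsigma)}\ \big|\
  X^+\models\psi^{\vec\varsigma[\varsigma/i],\,\omega_\Sigma}(\vec a_1,\dots,\vec a_k)
  \big\}\Big|.
\end{equation}
Let $\varphi^{\vec\varsigma,\omega}$ say that this sum is at least $m$. For $m=1$ we use
a disjunction of existentially quantified formulae, so that $\LL^k$ is translated into
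$\LL^K$. This establishes~\eqref{eq:translate}.

\smallskip
For a sentence $\varphi$, let $\varphi^*=\varphi^{\vec\varsigma,\omega_0}$, where each
$\varsigma_i$ is the shape of the label $c_1$. The state $\omega_0$ is safe here, since
$h(\emptyset)$ contains all vertices of $G$.

To evaluate $\varphi^*$ in $X^+$, compute the relation defined by
$\psi^{\vec\varsigma,\omega}$ for each subformula $\psi$ of $\varphi$ and each safe pair
$(\vec\varsigma,\omega)$. At quantifiers, evaluate~\eqref{eq:count} directly. Each
subformula gives a bounded number of relations, of arity at most $2rk$. So this takes
polynomial time, and it makes no use of a solution.
\end{proof}

%======================================================================
\section{Proof of the main results}\label{sec:proof}
%======================================================================

\subsection{Proof of Theorem~\ref{thm:hiding}}
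A rank system $S$ is a linearly ordered structure. The $i$th element of a linear order
is defined by a two-variable formula of size $O(i)$. Hence we can compute in polynomial
time an $\LL^r$-sentence $\psi_S$ which says, in a model of $\Theta$, that the system
described in~\ref{ax:system} is $S$. Put
\[
  \theta=\theta_0\wedge\Theta^\sharp,
  \qquad
  \theta_S=\theta\wedge\psi_S^\sharp .
\]

\ref{it:sound} Let $H\models\theta$. By Lemma~\ref{lem:three}, $D(H)$ is a model of
$\Theta$. Its old part $X$ describes a rank system $S$, which is the only one with
$H\models\theta_S$. The system $\Lambda(X)$ is solvable by Lemma~\ref{lem:cert}. The
algorithm $\Dec$ finds a solution $s$ by Gaussian elimination, and returns $S$ together
with $p\mapsto s\langle p\rangle$. By Lemma~\ref{lem:rank}, this is a solution of $S$ of
rank at most $\log_2|X|\leq\log_2|H|$.

\ref{it:complete} Choose $K$ and $G$ as in Proposition~\ref{prop:translate}. Given
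$\alpha$, compute $\tau$ and a solution $s$ of $\Lambda(X)$ for $X=X(S,d,\tau)$, using
Lemma~\ref{lem:rank}. Let
\[
  \Enc_k(S,\alpha,d)=\Gamma(Z(X,s,\omega_0)).
\]
This graph satisfies $\theta_S$ by Lemmas~\ref{lem:cert} and~\ref{lem:three}. Its vertex
set depends only on $S$ and $d$, and has size polynomial in $|S|$ and $2^d$.

\ref{it:sim} By Proposition~\ref{prop:translate} and Lemma~\ref{lem:first}, for each
$\CC^k$-sentence $\varphi$,
\begin{equation}\label{eq:final}
  \Enc_k(S,\alpha,d)\models\varphi
  \iff X(S,d,\tau)^+\models\varphi^*
  \iff X(S,d,0)^+\models\varphi^* .
\end{equation}
The algorithm $\Sim_k$ builds $X(S,d,0)^+$ and evaluates $\varphi^*$ in it, as in
Proposition~\ref{prop:translate}.

\ref{it:dim} Put $d_k=K$. If $\varphi\in\LL^k$, then $\varphi^*\in\LL^K$. So, by
Lemma~\ref{lem:first}\ref{it:dimension}, the last condition in~\eqref{eq:final} is the
same for all $d\geq K$. \qed

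\medskip
Combining the simulator with Lemma~\ref{lem:inv}, we can compute the invariant of a
graph that we may be unable to construct.

\begin{corollary}\label{cor:iota}
For each $k\geq3$ there is a polynomial-time function $\iota_k$ on rank systems such
that $\iota_k(S)=I_k(\Enc_k(S,\alpha,1))$ for every solution $\alpha$ of $S$ of rank at
most~$1$.
\end{corollary}

\begin{proof}
Run the algorithm of Lemma~\ref{lem:inv}\ref{it:oracle} with the number of vertices
given by Theorem~\ref{thm:hiding}\ref{it:complete}, and with $\Sim_k(S,1,-)$ as oracle.
Impose a polynomial clock, so that it also halts when $S$ has no such solution.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:canon}}
\ref{it:canonL} Suppose $\PP=\NP$. Since $\eqL{k}$ is decidable in polynomial time, we
can find by prefix search the lexicographically first graph among the smallest ones that
are equivalent to $H$. This is a canonisation.

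Conversely, let $c$ be a polynomial-time canonisation of $\eqL{k}$. We show how to
decide whether a Boolean circuit $C$ is satisfiable. Let $z$ be a fresh input. For
$N\geq1$, let $S_N$ be the system of Example~\ref{ex:circuit} for the circuit $C\vee z$,
with its free block replaced by the $N\times N$ matrix that has $z$ on the diagonal and
$\mathbf0$ elsewhere. The solutions of $S_N$ are of two sorts.
\begin{itemize}
\item Those with $z=1$ have rank $N$. We can write one down, say $\alpha_1$, by choosing
  the inputs of $C$ arbitrarily.
\item Those with $z=0$ have rank $0$, and correspond to the satisfying assignments
  of~$C$.
\end{itemize}

As $d_k$ is a constant and $c$ runs in polynomial time, there is a polynomial $f$ such
that
\[
  \big|c\big(\Enc_k(S_N,\alpha_0,d_k)\big)\big|\leq f(|C|+N)
\]
for all $C$, all $N$, and all solutions $\alpha_0$ of the second sort. Let $N$ be the
least integer such that $N\geq d_k$ and $2^N>f(|C|+N)$. Then $N=O(\log|C|)$, so we can
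compute
\[
  H=c\big(\Enc_k(S_N,\alpha_1,N)\big)
\]
in polynomial time. Since $k\geq3$, the graph $H$ satisfies $\theta_{S_N}$. Hence
$\Dec(H)$ provides a solution $\alpha$ of $S_N$ of rank at most $\log_2|H|$.

We claim that $C$ is satisfiable exactly when $\alpha(z)=0$. One direction is clear.
For the other, suppose that $C$ is satisfiable, and let $\alpha_0$ be a solution of the
second sort. By Theorem~\ref{thm:hiding}\ref{it:dim},
\[
  \Enc_k(S_N,\alpha_1,N)\eqL{k}\Enc_k(S_N,\alpha_0,d_k),
\]
so these two graphs have the same canonical form. Thus $|H|\leq f(|C|+N)<2^N$. It
follows that $\alpha$ has rank less than $N$, and so $\alpha(z)=0$.

\smallskip
\ref{it:canonC} Suppose that $\NP$ has canonical witnesses. The relation
$\rho(\iota,H)$ given by $I_k(H)=\iota$ is an $\NP$-relation, because $\iota$ contains
$|H|$ in unary. If $f$ selects canonical witnesses for it, then
$H\mapsto f(I_k(H),H)$ is a canonisation.

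Conversely, let $c$ be a polynomial-time canonisation of $\eqC{k}$, and let $\rho$ be an
$\NP$-relation. From $x$ we can compute a circuit $C_x$ whose satisfying assignments
encode the $w$ with $\rho(x,w)$. Given such a $w$, let $\alpha$ be the corresponding
solution of $S_{C_x}$, and compute
\[
  \Dec\big(c\big(\Enc_k(S_{C_x},\alpha,1)\big)\big).
\]
By Theorem~\ref{thm:hiding}\ref{it:sound} and~\ref{it:complete}, this yields a solution
of $S_{C_x}$, and hence a witness for $x$. By Theorem~\ref{thm:hiding}\ref{it:sim}, the
canonical form does not depend on $w$, so neither does this witness. The stated
consequences were recalled in~\S\ref{sec:prelim}. \qed

\begin{remark}
The two hardness arguments use very little about the equivalence relation. The first
applies to any equivalence relation between $\eqL{k}$ and $\eqL{3}$, and the second to
any equivalence relation between $\eqC{k}$ and $\eqL{3}$. The first also applies if
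equivalent inputs are only required to have isomorphic outputs.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:inversion}}
The set of invariants belongs to $\NP$, since we can guess the graph. For hardness, take
a circuit $C$, put $S=S_C$, and compute $\iota=\iota_k(S)$. Run the algorithm of
Lemma~\ref{lem:inv}\ref{it:eval} on $\theta_S$ and $\iota$, with a polynomial clock.
Output $\iota$ if the answer is ``true''. Otherwise output a fixed string that is not an
invariant.

If $C$ is satisfiable, then $\iota$ is the invariant of a model of $\theta_S$, so the
output is an invariant. Conversely, suppose that the output is $I_k(H)$. Then the test
was passed, so $H\models\theta_S$. By Theorem~\ref{thm:hiding}\ref{it:sound}, the system
$S$ has a solution, and $C$ is satisfiable.

A polynomial-time inversion decides the set of invariants: run it with a clock, and check
its output. If $\PP=\NP$, prefix search gives such an inversion. \qed

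\subsection{Proof of Theorem~\ref{thm:capture} and Corollary~\ref{cor:syntax}}
We first represent disjoint $\NP$-pairs by classes of graphs.

\begin{lemma}\label{lem:pair}
Let $(U_0,U_1)$ be a disjoint $\NP$-pair. There is a polynomial-time class $Q$ of graphs,
closed under $\eqL{3}$, with the following property. For each $k\geq3$ there is a
polynomial-time function that maps each $x\in U_1$ to the invariant $I_k$ of a graph in
$Q$, and each $x\in U_0$ to the invariant $I_k$ of a graph outside $Q$.
\end{lemma}

\begin{proof}
Given $x$, build a circuit with inputs $z$ and $\vec w$ that accepts when $\vec w$
encodes a witness for $x\in U_z$. Let $S_x$ be its system from
Example~\ref{ex:circuit}, preceded by fresh unknowns that are fixed to the bits of a
self-delimiting code for $x$. Then $S_x$ is computable from $x$ in polynomial time, and
conversely. The system $S_x$ has a solution with $z=b$ exactly when $x\in U_b$. Define
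\[
  Q=\{H\models\theta\mid \Dec(H)=(S_x,\alpha)\text{ for some $x$, and }\alpha(z)=1\}.
\]
This class is decidable in polynomial time. Since $U_0$ and $U_1$ are disjoint,
Theorem~\ref{thm:hiding}\ref{it:sound} shows that
\[
  H\in Q\iff H\models\theta_{S_x}\text{ for some }x\in U_1 .
\]
Hence $Q$ is closed under $\eqL{3}$. By Corollary~\ref{cor:iota}, the function
$x\mapsto\iota_k(S_x)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:capture}]
\ref{it:capC}$\Rightarrow$\ref{it:capL} holds because $\eqC{3}$ refines $\eqL{3}$.

\ref{it:capL}$\Rightarrow$\ref{it:capsep} Given a pair $(U_0,U_1)$, take $Q$ as in
Lemma~\ref{lem:pair}. By assumption and Fact~\ref{fact:otto}, we have
$Q=\{H\mid I_k(H)\in W\}$ for some $k$ and some $W\in\PP$. By Lemma~\ref{lem:inv}, lower
invariants are computable from higher ones in polynomial time, so we may assume that
$k\geq3$. The preimage of $W$ under the function of Lemma~\ref{lem:pair} separates the
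pair.

\ref{it:capsep}$\Rightarrow$\ref{it:capC} Let $Q$ be a polynomial-time class closed under
$\eqC{k}$. The sets $\{I_k(H)\mid H\notin Q\}$ and $\{I_k(H)\mid H\in Q\}$ form a
disjoint $\NP$-pair. If $W\in\PP$ separates it, then $Q=\{H\mid I_k(H)\in W\}$, and
Fact~\ref{fact:otto} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:syntax}]
Let $M_0,M_1,\dots$ be an effective syntax. For $b=0,1$, let $A_b$ be the set of triples
$(i,\iota,1^t)$ such that $M_i$ is produced from $i$ within $t$ steps, and $M_i$ answers
$b$ within $t$ steps on some graph $H$ with $I_k(H)=\iota$. Both sets are in $\NP$. They
are disjoint, because each $M_i$ decides a class closed under $\eqC{k}$.

Given a pair $(U_0,U_1)$, the class $Q$ of Lemma~\ref{lem:pair} is closed under both
$\eqL{k}$ and $\eqC{k}$. So it is decided by some $M_i$. Let $\iota$ be the function
given by that lemma for $k$. For a large enough polynomial $f$, the map
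$x\mapsto(i,\iota(x),1^{f(|x|)})$ sends $U_b$ into $A_b$ for $b=0,1$.
\end{proof}

%======================================================================
\section{Conclusion}
%======================================================================

Hintikka formulae determine the equivalence classes of the pebble game. We have shown
that from three pebbles onwards, under standard complexity assumptions, they are
computationally weaker than the structures they describe. Every member of a class may
contain an $\NP$ witness, while the formula for the class can be written down without
one. Together with Otto's results, this places the threshold for canonisation and
inversion between two and three variables.

Two gaps remain. We have shown that canonisation for $\CC^k$ is equivalent to the
existence of canonical witnesses, but not that it implies $\PP=\NP$. The argument for
$\LL^k$ compares equivalent graphs of different sizes, and $\CC^k$ has no such pairs. We
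also do not know whether the converse of Corollary~\ref{cor:syntax} holds.

Finally, the Hintikka formulae of~\cite{RR23} are available for many arboreal adjunctions
besides the modal and pebble ones. It would be interesting to find a condition on the
adjunction that separates those with efficient canonical forms from those in which
witnesses can be hidden.

\end{document}
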